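\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{qn}[theorem]{Question}
\newtheorem{eg}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\til}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Hyperbolic K\"ahler groups and questions of Toledo and Koll\'ar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth projective surface whose fundamental group $G$ is torsion-free and word hyperbolic, and for which $H^2(G,\Z G)$ is a nonzero free $\Z G$--module. This answers a question of Toledo in the negative. The same group shows that Koll\'ar's question on quasi-projective classifying spaces has a negative answer even for groups with a finite classifying space: no normal quasi-projective variety or compact K\"ahler manifold with fundamental group commensurable to $G$ has $\pi_2=0$. More generally, every integer $n\ge2$ is the homotopical height of a hyperbolic projective group, and Koll\'ar's question also fails for Poincar\'e duality groups.
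\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How well can algebraic varieties approximate the classifying space of a projective group? Biswas, Mj and Pancholi \cite{BMP} introduced an invariant to measure this. For a class $\mathcal C$ of manifolds, the \emph{homotopical height} $ht_{\mathcal C}(G)$ is the supremum of those $k$ for which some $U\in\mathcal C$ has $\pi_1(U)=G$ and $\pi_i(U)=0$ for $1<i<k$. We consider the classes $\mathcal{QP}$ of smooth quasi-projective varieties, $\mathcal K$ of compact K\"ahler manifolds, $\mathcal P$ of smooth projective varieties, and $\mathcal S\subset\mathcal P$ of those with Stein universal cover.

Throughout, \emph{commensurable} means commensurable up to finite kernels. This is the equivalence relation generated by homomorphisms with finite kernel and image of finite index.

\subsection{Motivational Problems}
Gromov \cite{Gr2} proved that infinite K\"ahler groups are one-ended, so that $H^1(G,\Z G)=0$. The next cohomology group is the subject of a question due to Toledo.

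\begin{qn}[{\cite[Question 1.11]{BMP}}]\label{q:toledo}
Must a K\"ahler group with $H^2(G,\Z G)\neq0$ be a surface group?
\end{qn}

The answer is yes when $ht_{\mathcal S}(G)>2$. It is virtually yes when $G$ is the fundamental group of a surface in $\mathcal S$ on whose $\pi_2$ it acts trivially \cite[Section 6.2]{BMP}.

Koll\'ar \cite[0.3.1]{Ko} asked whether every projective group is commensurable to a group with a quasi-projective classifying space. Dimca, Papadima and Suciu \cite{DPS} found counterexamples, and more have followed \cite{BMP,BL,NP}. As far as we know, all of them work because the group has no finite classifying space. This leaves the following form of the question.

\begin{qn}[{\cite[Question 1.9]{BMP}}]\label{q:kollar}
Let $G$ be a projective group.
\begin{enumerate}
\item If $G$ has type $FP_\infty$, is it commensurable to the fundamental group of an aspherical smooth quasi-projective variety?
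\item If $G$ has a finite classifying space, can one be chosen quasi-projective?
\item If $G$ has type $FP_k$, is it commensurable to a group with $ht_{\mathcal{QP}}\ge k$?
\end{enumerate}
\end{qn}

Some condition such as normality is needed in (2), since unions of affine subspaces realize all finite homotopy types.

\subsection{Outline of the Paper and Results}
We answer Question \ref{q:toledo} and all three parts of Question \ref{q:kollar} negatively.

\begin{theorem}\label{A}
For each $n\ge2$ there is a smooth projective $n$--fold $X$ with the following properties.
\begin{enumerate}
\item The universal cover of $X$ is Stein and is homotopy equivalent to a wedge of $n$--spheres.
\item The group $G=\pi_1(X)$ is word hyperbolic, has a finite classifying space, and has cohomological dimension $2n$.
\item $H^n(G,\Z G)$ is a nonzero free $\Z G$--module.
\end{enumerate}
\end{theorem}

The case $n=2$ settles Question \ref{q:toledo}.

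\begin{theorem}\label{B}
The group $G$ in Theorem \ref{A} can be chosen so that the following holds. Let $U$ be a connected normal quasi-projective variety or compact K\"ahler manifold with $\pi_1(U)$ commensurable to $G$. Then $\pi_i(U)\otimes\Q\ne0$ for some $2\le i\le n$. In particular,
\[ht_{\mathcal{QP}}(G)=ht_{\mathcal K}(G)=ht_{\mathcal P}(G)=ht_{\mathcal S}(G)=n.\]
\end{theorem}

Thus Question \ref{q:kollar}(3), which is trivially true for $k=2$, fails for every $k\ge3$. Poincar\'e duality does not rescue Koll\'ar's question either.

\begin{theorem}\label{C}
For each $n\ge2$ there is a hyperbolic projective group which is a Poincar\'e duality group of dimension $2n$, and which is not commensurable to the fundamental group of any aspherical normal quasi-projective variety or aspherical compact K\"ahler manifold.
\end{theorem}

The variety $X$ is an abelian cover of a compact ball quotient, branched along totally geodesic divisors. Two branches of these divisors are either very far apart or are two faces of a standard complex simplex. Over each simplex, $X$ contains a Brieskorn--Pham Milnor fibre (Section \ref{s:local}). We prove that coning off these Milnor fibres gives a $K(G,1)$ (Section \ref{s:global}). The kernel and cokernel of their intersection form then compute $H^*(G,\Z G)$ (Section \ref{s:coh}). Harmonic maps show that a variety with the same fundamental group cannot get rid of this extra homology (Section \ref{s:rigid}). The three theorems are deduced in Section \ref{s:ex}.

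The construction builds on the branched covers of Mostow--Siu \cite{MS}, Zheng \cite{Zh} and Stover--Toledo \cite{ST}. The closest earlier work is OpenAI's counterexample to the Shafarevich conjecture \cite{OAI}. That paper also plants a prescribed finite hyperplane configuration in an arithmetic ball quotient, branches along it using \cite{ST}, and applies a local-to-global principle for hyperbolicity. Its aim is to control the image of the fundamental group of one subvariety. Here we determine the homotopy type of the universal cover, and we constrain all other varieties with the same fundamental group. The idea that links of cone points in an aspherical space are visible at infinity goes back to Davis and Januszkiewicz \cite{DJ}.

\section{Preliminaries}

\subsection{Preliminaries on negative curvature}
Let $\B$ be complex hyperbolic $n$--space, with curvature in $[-4,-1]$. We write $B(b,t)$ for an open metric ball.

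\begin{lemma}\label{l:foot}
There is $\delta>0$ with the following properties. Fix $o\in\B$ and put $\phi=d(o,\cdot)$. For a closed convex set $A$, let $z_A$ be its \emph{foot}, the point of $A$ nearest to $o$.
\begin{enumerate}
\item[(a)] If $w\in A$, the geodesic $[o,w]$ passes within $\delta$ of $z_A$.
\item[(b)] If $w\in A$ and $d(w,z_A)\ge1$, then $d\phi<-1/2$ on the unit vector at $w$ pointing towards $z_A$.
\item[(c)] If finitely many closed convex sets meet pairwise, some point is within $4\delta$ of all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is standard, since the angle at $z_A$ is at least $\pi/2$. Along $[z_A,w]$ the function $u=\cosh\phi$ satisfies $u''\ge u$ and $u'(0)\ge0$. Hence $\phi'(s)\ge u'/u\ge\tanh s$, which gives (b).

For (c), let $A$ be the set farthest from $o$. Let $A'$ be another, and take $w\in A\cap A'$. Choose $p,p'\in[o,w]$ within $\delta$ of $z_A,z_{A'}$ respectively. Then $\phi(p)\ge\phi(p')-2\delta$, so $p$ is within $2\delta$ of $[p',w]$. This segment is within $\delta$ of $A'$. Therefore $d(z_A,A')\le4\delta$.
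\end{proof}

\begin{theorem}[{Gromov \cite{Gr1}; see \cite[Theorem A.1]{Co}}]\label{t:CH}
For every $\delta_0>0$ there is $r_0$ such that a simply connected length space, all of whose balls of radius $r_0$ are $\delta_0$--hyperbolic, is Gromov hyperbolic.
\end{theorem}

\subsection{Preliminaries on branched covers}

\begin{theorem}[{\cite[Section 5]{ST}, \cite[Theorem 1]{Zh}}]\label{t:ST}
Let $D$ be a smooth totally geodesic divisor in a compact ball quotient $M$ of dimension $n\ge2$, and let $m\ge2$.
\begin{enumerate}
\item[(a)] If $\pi_1(M)$ is a congruence arithmetic lattice of simple type, then $\mathcal O(D)$ acquires an $m$--th root on some finite unramified cover of $M$.
\item[(b)] A cyclic $m$--fold cover of $M$ branched to order $m$ along $D$ has a K\"ahler metric of strongly negative curvature in the sense of Siu.
\end{enumerate}
\end{theorem}

We shall use an elementary \emph{lifting principle} for covers given by equations $y_i^{m_i}=f_i(x)$. Consider a homotopy in the base, parametrized by $s\in[0,1]$. Suppose that along each track each $f_i$ either vanishes identically or is nonzero for $s<1$. Then the homotopy lifts to the cover. Indeed, one continues each root $y_i$ along the track, and continuity at the zeros of $f_i$ follows from $|y_i|^{m_i}=|f_i|$.

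\subsection{Preliminaries on K\"ahler manifolds}
By the Eells--Sampson theorem, every map from a compact Riemannian manifold to a compact negatively curved manifold is homotopic to a harmonic map. This map is unique unless its image is a point or a closed geodesic \cite{Ha}. We call a map $\pm$holomorphic if it is holomorphic or antiholomorphic. Such maps between K\"ahler manifolds are harmonic.

\begin{theorem}\label{t:harm}
Let $f$ be a harmonic map defined on a compact K\"ahler manifold.
\begin{enumerate}
\item[(a)] {\rm(\cite[Section 7]{CT}, \cite[Chapter 6]{ABCKT})} If the target is a compact ball quotient, then $f$ has image in a closed geodesic, or factors through a holomorphic map to a compact Riemann surface, or is $\pm$holomorphic.
\item[(b)] {\rm(\cite[Theorem 1]{Si})} If the target is compact K\"ahler with strongly negative curvature and $f$ has real rank at least $4$ somewhere, then $f$ is $\pm$holomorphic.
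\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.1]{To}}]\label{t:totaro}
Let $P_1,P_2,P_3$ be pairwise disjoint, connected, nonzero effective divisors on a smooth projective variety $W$, with proportional rational cohomology classes. Then there is a morphism from $W$ to a smooth curve, with connected fibres, such that each $P_j$ is a rational multiple of a fibre.
\end{theorem}

\section{The Local Model}\label{s:local}

Fix $n\ge2$ and integers $m_0,\dots,m_n\ge2$, and put $I=\{0,\dots,n\}$. Choose $c\in\Q(\sqrt2)$ with $1/n<c<1/(n-1)$ whose Galois conjugate has absolute value less than $1/n$. Let $h$ be the Hermitian form on $\C^{n+1}$ given in the standard basis by
\[h(v_i,v_i)=1,\qquad h(v_i,v_j)=-c\quad(i\ne j).\]
Its eigenvalues are $1+c$, with multiplicity $n$, and $1-nc$. So $h$ has signature $(n,1)$, and its Galois conjugate is positive definite. Any $n$ of the $v_i$ span a positive definite subspace.

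We realize $\B$ as the space of negative lines. In the coordinates $x_i=h(x,v_i)$ we have
\[(1+c)\,h(x,x)=\sum|x_i|^2-\kappa\Big|\sum x_i\Big|^2,\qquad \kappa=\frac c{nc-1}>1.\]
Thus $\B=\{x:\sum x_i=1,\ \sum|x_i|^2<\kappa\}$. In this affine chart metric balls are ellipsoids. Hence a finite intersection of metric balls is convex both geodesically and affinely.

The hyperplanes $H_i=\{x_i=0\}$ form the \emph{standard arrangement}. For $\sigma\subsetneq I$ the \emph{flat} $F_\sigma=\bigcap_{i\in\sigma}H_i$ is nonempty, while $\bigcap_{i\in I}H_i=\emptyset$. The simplex $\Delta=\{x_i\ge0,\ \sum x_i=1\}$ lies in $\B$. It is the geodesic convex hull of the $n+1$ zero-dimensional flats. For $\sigma\subset I$ put
\[N_\sigma=\{(x,y)\in\B\times\C^\sigma: y_i^{m_i}=x_i\text{ for }i\in\sigma\},\qquad N=N_I.\]
Then $N$ is an open subset of the Milnor fibre $\Phi=\{\sum y_i^{m_i}=1\}$. The preimage $J\subset N$ of $\Delta$ is the join of $n+1$ finite sets of sizes $m_0,\dots,m_n$. It is a wedge of $\prod(m_i-1)$ spheres of dimension $n$, up to homotopy, and in particular it is simply connected.

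\subsection{Topology of the model}
The following is a variant of Pham's retraction \cite{Ph}.

\begin{lemma}\label{l:local}
Let $\Omega$ be $\B$ or a finite intersection of metric balls.
\begin{enumerate}
\item[(a)] If $\sigma\ne I$ and $\Omega$ meets $F_\sigma$, then the preimage of $\Omega$ in $N_\sigma$ is contractible.
\item[(b)] If $\Delta\subset\Omega$, then the preimage of $\Omega$ in $N$ deformation retracts onto $J$. So does $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the homotopy $(1-s)x+s\,r(x)$. In (a), let $r(x)$ be a fixed point of $F_\sigma\cap\Omega$; it has a single preimage in $N_\sigma$. In (b), put $r(x)_i=(\operatorname{Re}x_i)^+/\sum_j(\operatorname{Re}x_j)^+$. In both cases each relevant coordinate vanishes identically along a track or is nonzero for $s<1$. So the lifting principle applies.
\end{proof}

Let $Q:H_n(J)\to H^n(J)$ be the intersection form of $N$, which is also that of $\Phi$. Up to composition with an isomorphism, $Q$ is the monodromy of $\Phi$ minus the identity. The eigenvalues of the monodromy are the products $\zeta_0\cdots\zeta_n$ with $\zeta_i^{m_i}=1$ and $\zeta_i\ne1$ \cite[Sections 8--9]{Mi}. Consequently
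\begin{equation}\label{e:Q}
\operatorname{rank}\ker Q=\#\{\zeta:\zeta_0\cdots\zeta_n=1\},\qquad
|\det Q|=\prod_\zeta|1-\zeta_0\cdots\zeta_n|.
\end{equation}

\subsection{Geometry of the model}
We give every branched cover of $\B$ the length metric in which a path has the same length as its projection.

\begin{lemma}\label{l:hyp}
Each $N_\sigma$ is Gromov hyperbolic.
\end{lemma}

\begin{proof}
Identify $\B$ affinely with the unit ball and put $\varrho=1-|z|^2$. The metric is $|dz|^2/\varrho+|\partial\varrho|^2/\varrho^2$. All flats are transverse to $\partial\B$, so $\partial\B$ has a smooth collar, with normal coordinate $\varrho$, in which every $H_i$ is a product.

Put $t=-\log\varrho$ and $\eta=\operatorname{Im}\partial\varrho|_{\partial\B}$. If $v$ denotes the component of a vector along $\partial\B$, then $\operatorname{Im}\partial\varrho=\eta(v)+O(|d\varrho|+\varrho|v|)$. So on the collar the norm is comparable to
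\[|dt|+\|v\|_t,\qquad\text{where }\|v\|_t=e^t|\eta(v)|+e^{t/2}|v|.\]
After shifting $t$, the space $N_\sigma$ is therefore quasi-isometric to $\Lambda\times[0,\infty)$ with this length structure. Here $\Lambda$ is the corresponding branched cover of $\partial\B$, which is compact and connected. The length metrics $d_t$ that $\|\cdot\|_t$ defines on $\Lambda$ satisfy $d_{t+s}\ge e^{s/2}d_t$ for $s\ge0$.

Let $D$ be the diameter of $d_0$. For $p=(z,t)$ and $p'=(z',t')$, let $u(p,p')$ be the largest $u\le\min(t,t')$ with $d_u(z,z')\le D$. Crossing at level $u$ shows that $d(p,p')\le t+t'-2u+D$. A path from $p$ to $p'$ with lowest level $s$ has length at least $t+t'-2s+d_s(z,z')$, and $d_s(z,z')\ge De^{(s-u)/2}$ if $s>u$. Hence $d(p,p')=t+t'-2u+O(1)$. So $u$ is the Gromov product based at level $0$, up to a bounded error. Finally, the triangle inequality for $d_s$ gives
\[u(p,p'')\ge\min\{u(p,p'),u(p',p'')\}-\log4.\qedhere\]
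\end{proof}

\section{Sparse Arrangements and their Covers}\label{s:global}

In this section $R$ is a constant which is sufficiently large in terms of $n$, $c$ and the $m_i$. None of the other constants depends on $R$.

\subsection{The arrangement}
Let $\mathcal O=\Z[e^{\pi i/4}]$. For $q\ge3$, let $\Gamma(q)$ be the group of matrices in $GL_{n+1}(\mathcal O)$ that preserve $h$ and are congruent to $1$ modulo $q$. It embeds in $PU(n,1)$ as a torsion-free cocompact congruence lattice of simple type. From now on, a \emph{hyperplane of colour $i$} is a set $w^\perp\subset\B$ with $w\in\Gamma(q)v_i$.

\begin{lemma}\label{l:gap}
Let $q$ be large in terms of $R$. If $w\in\Gamma(q)v_i$, $w'\in\Gamma(q)v_j$ and $d(w^\perp,w'^\perp)\le R$, then $h(w,w')=h(v_i,v_j)$. If moreover $i=j$, then $w=w'$.
\end{lemma}

\begin{proof}
Choose a positive integer $\nu$ with $\nu c\in\mathcal O$. Then $\nu(h(w,w')-h(v_i,v_j))\in q\mathcal O$. Under the embeddings fixing $\sqrt2$ we have $|h(w,w')|\le\cosh R$. Under the others we have $|h(w,w')|\le1$, by the Cauchy--Schwarz inequality. If $q>\nu(\cosh R+1)$, our element of $q\mathcal O$ has all its conjugates smaller than $q$, so it is zero. If $i=j$, it follows that $h(w-w',w-w')=0$. Since the conjugate form is definite, $w=w'$.
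\end{proof}

Fix such a $q$. A \emph{clique} is a set of hyperplanes at pairwise distance at most $R$. By Lemma \ref{l:gap} and Witt's theorem, a holomorphic isometry carries any clique onto a subset of the standard arrangement, preserving colours. So a clique $\sigma$ has at most $n+1$ members, and any two of them meet.

If $|\sigma|\le n$, the clique has a flat $F_\sigma$, with $F_\emptyset=\B$. We call any point of $F_\sigma$ a \emph{core} of $\sigma$. If $|\sigma|=n+1$, it has a simplex $\Delta_\sigma$, which we call its core. Distinct simplices are disjoint when $R>2\operatorname{diam}\Delta$, because otherwise the union of their cliques would be a clique.

\begin{lemma}\label{l:helly}
There is a constant $C>0$ with the following property. Let $\sigma$ be a clique. Suppose that finitely many balls $B(b_j,t_j)$ meet one another and meet every member of $\sigma$. Then $\bigcap_jB(b_j,t_j+C)$ contains a core of $\sigma$.
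\end{lemma}

\begin{proof}
Lemma \ref{l:foot}(c) gives a point $b$ within $4\delta$ of all the balls and all members of $\sigma$. Move $\sigma$ to standard position, and represent $b$ by a vector with $h(b,b)=-1$. Then $|h(b,v_i)|\le\sinh4\delta$ for $i\in\sigma$. If $\sigma\ne I$, this bounds the projection of $b$ to the positive definite span of these $v_i$, and hence bounds $d(b,F_\sigma)$. If $\sigma=I$, it bounds $b$ itself.
\end{proof}

Call a finite intersection of balls $\Omega$ \emph{admissible} if the hyperplanes meeting it form a clique and $\Omega$ contains a core of that clique. Put $C_1=(n+2)C$.

\begin{lemma}\label{l:adm}
Let $b\in\B$, and let $t>0$ satisfy $2(t+C_1)\le R$. There is $t'\in[t+C,t+C_1]$ such that every hyperplane meeting $B(b,t')$ meets $B(b,t'-C)$. The ball $B(b,t')$ is admissible. For the standard arrangement alone, the same holds for every $t>0$.
\end{lemma}

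\begin{proof}
At most $n+1$ hyperplanes meet $B(b,t+C_1)$. So one of the $n+2$ intervals $[t+jC,t+(j+1)C)$, $0\le j\le n+1$, contains none of their distances from $b$. Let $t'$ be its right endpoint, and apply Lemma \ref{l:helly} to $B(b,t'-C)$.
\end{proof}

\subsection{The varieties}
The hyperplanes of colour $i$ project to a smooth totally geodesic divisor in $\B/\Gamma(q)$. By Theorem \ref{t:ST}(a), there is a finite cover $M=\B/\Gamma$ on which each of these divisors $D_i$ is divisible by $m_i$ in the Picard group. Let $X_i\to M$ be the resulting cyclic cover of degree $m_i$, and put
\[X=X_0\times_M\cdots\times_MX_n,\qquad \wh X=X\times_M\B .\]
Since $\sum D_i$ has normal crossings, $X$ is smooth and projective. The manifold $\wh X$ is given over $\B$ by equations $y_i^{m_i}=f_i$, where the holomorphic function $f_i$ vanishes simply on the hyperplanes of colour $i$ and nowhere else.

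Write $X(\Omega)$ for the preimage of $\Omega\subset\B$ in $\wh X$. Let $\Omega$ be admissible, with clique $\sigma$ in standard position. Nowhere vanishing holomorphic functions on $\Omega$ have roots of all orders. Therefore
\begin{equation}\label{e:loc}
X(\Omega)\text{ is a disjoint union of copies of the preimage of $\Omega$ in }N_\sigma.
\end{equation}
There is just one copy if $|\sigma|=n+1$. In particular $\wh X$ is connected, and the preimage $J_\sigma$ of each simplex $\Delta_\sigma$ is a copy of $J$. Put
\[G=\pi_1(X),\qquad G_i=\pi_1(X_i),\qquad K=\pi_1(\wh X)=\ker(G\to\Gamma).\]

The group $\Gamma$ permutes the simplices freely, with a finite number $e\ge1$ of orbits. So $X$ contains $e$ disjoint copies of $J$. Triangulate $X$ so that they are subcomplexes, and let $Y$ be the finite complex obtained by attaching a cone to each. Since $J$ is simply connected, $\pi_1(Y)=G$.

Let $\wh Y\supset\wh X$ be the $\Gamma$--cover of $Y$. Let $Y(\Omega)\subset\wh Y$ be the union of $X(\Omega)$ and the cones on those $J_\sigma$ with $\Delta_\sigma\subset\Omega$. By \eqref{e:loc} and Lemma \ref{l:local},
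\begin{equation}\label{e:contr}
\text{if $\Omega$ is admissible, all components of $Y(\Omega)$ are contractible.}
\end{equation}

\subsection{Asphericity}
The next proposition is the main topological step.

\begin{prop}\label{p:morse}
For every local system $\mathcal L$ on $\wh Y$ and every $k\ge2$, we have $H_k(\wh Y;\mathcal L)=0$.
\end{prop}

\begin{proof}
We omit $\mathcal L$ from the notation. Fix $o\in\B$, and put $\phi=d(o,\cdot)$ and $B_r=B(o,r)$. Set
\[a=\operatorname{diam}\Delta+1,\quad L=C_1+1,\quad L'=L+4a+4\delta,\quad t=L'+a+4L+1,\]
and assume $R\ge2(t+C_1)$. We show that for $r>L+a$, the groups $H_k(Y(B_r))$ and $H_k(Y(B_{r-1}))$ have the same image in $H_k(\wh Y)$. This suffices, because every class comes from some $Y(B_r)$, and $B_{L+a}$ lies in an admissible ball.

\smallskip\noindent\emph{Step 1: a flow.}
Let $z_\sigma$ be the foot of the flat $F_\sigma$; in particular $z_\emptyset=o$. Let $\Sigma$ be the union of the closed balls of radius $a$ about all the feet. The vertices of a simplex are feet, so every simplex lies in the interior of $\Sigma$.

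We construct a smooth vector field $\xi$ on $\B$ such that
\begin{itemize}
\item $\xi$ is tangent to every hyperplane and vanishes on every simplex;
\item $|\xi|\le2$ and $d\phi(\xi)\le0$ everywhere;
\item $d\phi(\xi)\le-1/2$ outside $\Sigma$.
\end{itemize}
On the interior of $\Sigma$, take the zero field. At any other point $x$, let $\sigma$ be the set of hyperplanes through $x$, and take the unit vector pointing towards $z_\sigma$. It is tangent to $F_\sigma$, and Lemma \ref{l:foot}(b) applies to it. Extend it as an affinely constant field to a small neighbourhood of $x$ which avoids $o$, the simplices and the other hyperplanes. A partition of unity now gives $\xi$.

The flow of $\xi$ preserves each hyperplane, so it lifts to $\wh X$. It extends to $\wh Y$ by the identity on the cones.

Call a foot $z$ \emph{active} if $r-L-a\le\phi(z)\le r+a$. There are finitely many active feet, and $o$ is not one of them. A trajectory that starts in $B_r$ and avoids $\Sigma$ for time $2L$ ends in $B_{r-L}$. So after time $2L$, every point of $B_r$ lies in $B_{r-L}$ or within $a+4L$ of an active foot. Also, every simplex in $B_r$ lies in $B_{r-L}$ or within $a$ of an active foot.

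\smallskip\noindent\emph{Step 2: active feet form small clusters.}
Suppose that $z_\sigma,z_\tau$ are active and $d(z_\sigma,z_\tau)\le R$. Then $\sigma\cup\tau$ is a clique. Its core provides points $w\in F_\sigma$ and $w'\in F_\tau$ with $d(w,w')\le a$. The geodesics $[o,w]$ and $[o,w']$ lie within $a$ of each other, and they pass within $\delta$ of $z_\sigma$ and $z_\tau$ respectively. Hence
\[d(z_\sigma,z_\tau)\le|\phi(z_\sigma)-\phi(z_\tau)|+2a+4\delta\le L'.\]

Choose a maximal family of active feet $b_j$ at pairwise distance greater than $R$. Every active foot is then within $L'$ of some $b_j$. Lemma \ref{l:adm} gives admissible balls $\Omega_j=B(b_j,t_j)$ with $t+C\le t_j\le t+C_1$, and these are pairwise disjoint. By Step 1, the flow deforms $Y(B_r)$ into
\[P'=Y(B_{r-L})\cup\bigcup_jY(\Omega_j).\]

\smallskip\noindent\emph{Step 3: excision.}
By the pigeonhole argument of Lemma \ref{l:adm}, there is $s_j\in[r-L+C,r-1]$ such that no hyperplane meeting $\Omega_j$ has distance from $o$ in $[s_j-C,s_j)$. Put $\Omega'_j=\Omega_j\cap B_{s_j}$.

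A hyperplane meeting $\Omega'_j$ meets both $B(b_j,t_j-C)$ and $B_{s_j-C}$. These two balls meet each other, because $\phi(b_j)\le r+a<(r-L)+t$. So $\Omega'_j$ is admissible by Lemma \ref{l:helly}. Put
\[P=Y(B_{r-L})\cup\bigcup_jY(\Omega'_j)\subset Y(B_{r-1}).\]
Then $P\cap Y(\Omega_j)=Y(\Omega'_j)$. All these spaces consist of an open subset of $\wh X$ together with some entire cones, so excision applies. With \eqref{e:contr} it gives
\[H_k(P',P)=\bigoplus_jH_k\big(Y(\Omega_j),Y(\Omega_j')\big)=0\qquad(k\ge2).\]
Thus $H_k(P)\to H_k(P')$ is onto, which proves the claim.
\end{proof}

\section{Consequences in Group Cohomology}\label{s:coh}

Tildes denote universal covers.

\begin{theorem}\label{t:top}
The following hold.
\begin{enumerate}
\item[(a)] $Y$ is a finite $K(G,1)$. In particular, $G$ is torsion-free.
\item[(b)] $H_k(K';\Z)=0$ for every subgroup $K'\subset K$ and every $k\ge2$.
\item[(c)] $H_n(\wh X)$ and $H_n(\til X)$ are the direct sums of the groups $H_n(J)$, taken over the copies of $J$ in these spaces.
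\item[(d)] $\til X$ is Stein and is homotopy equivalent to a wedge of $n$--spheres.
\item[(e)] $G$ is word hyperbolic.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{p:morse}, every covering space of $\wh Y$ has zero homology in degrees at least $2$. So $\til Y$ is contractible, and (a) and (b) follow. The exact sequences of the pairs $(\wh Y,\wh X)$ and $(\til Y,\til X)$ give (c). They also show that $\til X$ has no reduced homology outside degree $n$. As $\til X$ is simply connected and $H_n(\til X)$ is free, $\til X$ is a wedge of spheres up to homotopy. The manifold $\wh X$ is finite over $\B$, so it is Stein, and so is its unramified cover $\til X$. This proves (d).

For (e), let $\delta_0$ be a common hyperbolicity constant for the spaces $N_\sigma$ (Lemma \ref{l:hyp}). Let $r_0$ be as in Theorem \ref{t:CH}, and assume $R\ge2(3r_0+C_1)$. Given $x\in\til X$ over $b\in\B$, choose an admissible ball $\Omega$ centred at $b$ of radius greater than $3r_0$. The components of $X(\Omega)$ are simply connected, so they lift homeomorphically to $\til X$. Shortest paths between points of the $r_0$--ball about $x$ stay over $\Omega$. By \eqref{e:loc}, this ball is therefore isometric to a ball in some $N_\sigma$. So $\til X$ is hyperbolic. The group $G$ acts on it properly and cocompactly by isometries.
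\end{proof}

\begin{theorem}\label{t:coh}
As $G$--modules,
\[H^k(G,\Z G)\cong\begin{cases}(\ker Q\otimes\Z G)^e&\text{if }k=n,\\(\operatorname{coker}Q\otimes\Z G)^e&\text{if }k=n+1,\\ \Z&\text{if }k=2n,\\0&\text{otherwise.}\end{cases}\]
In particular, $G$ has cohomological dimension $2n$.
\end{theorem}

\begin{proof}
We have $H^k(G,\Z G)=H^k_c(\til Y)$. By Poincar\'e duality $H^k_c(\til X)=H_{2n-k}(\til X)$, which vanishes unless $k=n$ or $k=2n$. The complement $\til Y\smallsetminus\til X$ is a disjoint union of open cones. Its compactly supported cohomology is $\bigoplus H^n(J)$, concentrated in degree $n+1$. The exact sequence of the pair gives the result for $k\ne n,n+1$, and it gives
\[0\longrightarrow H^n_c(\til Y)\longrightarrow H_n(\til X)\longrightarrow\bigoplus H^n(J)\longrightarrow H^{n+1}_c(\til Y)\longrightarrow0 .\]
The middle map sends a class to its intersection numbers with the cycles in the copies of $J$. We know that $H_n(\til X)=\bigoplus H_n(J)$. The copies of $J$ are disjoint, and each has a neighbourhood isomorphic to a neighbourhood of $J$ in $N$. So the middle map is $\bigoplus Q$. Finally, $G$ permutes the summands freely with $e$ orbits.
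\end{proof}

\section{Groups without a Quasi-projective $K(G,1)$}\label{s:rigid}

Let $U$ be a connected normal quasi-projective variety or compact K\"ahler manifold, with $\pi_1(U)$ commensurable to $G$. Since $G$ is torsion-free, a homomorphism to $G$ kills all finite subgroups. By induction along a chain of commensurabilities, some subgroup of finite index in $\pi_1(U)$ maps to $G$ with finite kernel and image of finite index.

Passing to a finite cover of $U$ does not change its higher homotopy groups. So we assume that there is a homomorphism
\[\rho:\pi_1(U)\longrightarrow G\]
with finite kernel and with image $G_\rho$ of finite index. Let $U_\rho$ be the cover corresponding to $\ker\rho$, and let $\bar\rho$ be the composite of $\rho$ with $G\to\Gamma$. Fix projections $p_i:\til X\to\til X_i$ and $\til X_i\to\B$, equivariant for $G\to G_i\to\Gamma$.

\subsection{Restrictions from harmonic maps}

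\begin{prop}\label{p:rigid}
There are continuous $G_\rho$--equivariant maps $g_i:U_\rho\to\til X_i$, $i\in I$, which all have the same projection to $\B$.
\end{prop}

\begin{proof}
Let $V\to U$ be a resolution of singularities, with $V=U$ in the K\"ahler case. By normality its fibres are connected, so $\pi_1(V)\to\pi_1(U)$ is onto. We regard $\rho$ and $\bar\rho$ as defined on $\pi_1(V)$. Let $\omega$ be the K\"ahler class of $M$.

\smallskip\noindent\emph{Step 1: no factorization through a curve.}
Let $U_1\to U$ be a connected finite unramified cover, with induced resolution $V_1$. We claim that $\bar\rho|_{\pi_1(V_1)}$ does not factor through $\psi_*$ for any holomorphic map $\psi$ from $V_1$ to a Riemann surface $S$.

Suppose that it does. If $\psi$ were nonconstant on a fibre of $V_1\to U_1$, the fundamental group of that fibre would have image of finite index in $\pi_1(S)$. Then $\bar\rho$ would have finite image, which is false. So $\psi$ descends to a continuous map on $U_1$, and $\pi_1(U_1)\to\Gamma$ factors through $\pi_1(S)$. Hence $\omega^2$ pulls back to zero in the real cohomology of the group $\pi_1(U_1)$. But this group has the real cohomology of a subgroup of finite index in $G$, and $\omega^2$ is nonzero on every finite cover of $X$. This proves the claim. In particular $d=\dim V\ge2$.

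\smallskip\noindent\emph{Step 2: $\rho$ extends to a compactification.}
In the K\"ahler case put $\overline V=V$. Otherwise, let $\overline V$ be a smooth projective compactification with simple normal crossing boundary. Let $E$ be the union of the boundary components whose meridians are not killed by $\rho$. Then $\rho$ is defined on $\pi_1(\overline V\smallsetminus E)$, and we must show that $E$ is empty.

Suppose not. Let $Z$ be a connected component of $E$, and let $T$ be a small regular neighbourhood of $Z$. Near each point of $Z$, the local fundamental group of $T\smallsetminus Z$ is abelian and has nontrivial image in $G$. In a torsion-free hyperbolic group, a nontrivial abelian subgroup lies in a unique maximal cyclic subgroup, and that subgroup is its own normalizer. Since $Z$ is connected, transport along paths in $T\smallsetminus Z$ identifies these local maximal cyclic subgroups with one another. So $\rho(\pi_1(T\smallsetminus Z))$ normalizes one of them, and is therefore infinite cyclic. This gives a class $\theta\in H^1(T\smallsetminus Z;\Z)$ that is nonzero on the meridian of each component of $Z$.

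The image of $\bar\rho$ is residually finite and is not metabelian. So it has a finite quotient in which the image of this cyclic group has index at least $3$. Let $V_1\to V$ be the corresponding cover. Choose a smooth projective compactification $W$ of $V_1$ which maps to $\overline V$, is unramified over $\overline V\smallsetminus E$, and in which the preimage of $E$ is a normal crossing divisor. The preimage of $T$ has at least three components $T_1,T_2,T_3$.

The residues of the pullback of $\theta$ define a nonzero divisor $A_j$, compactly supported in $T_j$, whose class in $H^2(T_j)$ is zero. For an ample class $H$ on $W$ we thus have $A_j^2H^{d-2}=0$. Replacing the coefficients of $A_j$ by their absolute values cannot decrease this number. So some connected nonzero effective divisor $P_j\subset T_j$ satisfies $P_j^2H^{d-2}\ge0$. The $P_j$ are disjoint, so by the Hodge index theorem their classes are proportional. By Theorem \ref{t:totaro}, they are supported on fibres of a morphism $\psi$ from $W$ to a curve, with connected fibres.

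Put $S=\psi(V_1)$. Over a dense Zariski open set $S^\circ\subset S$, the map $\psi|_{V_1}$ is a fibre bundle with connected fibre. Fibres near $P_1$ lie in $T_1$, so $\bar\rho$ maps the fundamental group of the fibre onto a cyclic group. This group is normal in a lattice of $PU(n,1)$, hence trivial. So $\bar\rho$ induces a homomorphism $\pi_1(S^\circ)\to\Gamma$. A loop around a point of $S\smallsetminus S^\circ$ has a nonzero power which lifts to the boundary of a small disc in $V_1$. As $\Gamma$ is torsion-free, the loop maps to the identity. Thus $\bar\rho$ factors through $\pi_1(S)$, contradicting Step 1.

\smallskip\noindent\emph{Step 3: construction of the maps.}
Let $g:\overline V\to M$ be the harmonic map inducing $\bar\rho$. By Theorem \ref{t:harm}(a) and Step 1, it is $\pm$holomorphic and its image has complex dimension at least $2$. So $g^*\omega^2\neq0$ in cohomology.

Give $X_i$ the metric of Theorem \ref{t:ST}(b). Let $g_i:\overline V\to X_i$ be a harmonic map inducing $\rho$ followed by $G\to G_i$. Its composite with $X_i\to M$ is homotopic to $g$. Hence $g_i^*$ is nonzero on $H^4$, and $g_i$ has real rank at least $4$ somewhere. By Theorem \ref{t:harm}(b), $g_i$ is $\pm$holomorphic. Its composite with $X_i\to M$ is then harmonic, so it equals $g$.

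On a fibre of $V\to U$ the map $g_i$ lifts to $\til X_i$. Such a fibre is compact and connected, and $\til X_i\to\B$ has discrete fibres, so the lift is constant. Thus $g_i$ descends to $U$. Take its equivariant lift $U_\rho\to\til X_i$. The resulting maps to $\B$ are $\bar\rho$--equivariant lifts of the same map. They coincide, because the image of $\bar\rho$ has trivial centralizer.
\end{proof}

\subsection{Aspherical models}

\begin{theorem}\label{t:asph}
For any choice of the $m_i\geq2$, the space $U$ is not aspherical.
\end{theorem}

\begin{proof}
Suppose that it is. Then $\pi_1(U)$ is torsion-free, so $\rho$ is injective. Thus $U$ is homotopy equivalent to the finite cover $Y_\rho=\til Y/G_\rho$. Since $X$ is the fibre product of the $X_i$, Proposition \ref{p:rigid} gives a map $U\to X$ whose composite with $X\to M$ induces $\bar\rho$. We obtain a map
\[f:\ X_\rho=\til X/G_\rho\hookrightarrow Y_\rho\simeq U\longrightarrow X .\]
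Its composite with $X\to M$ is homotopic to the natural finite map $X_\rho\to M$, so $f$ has nonzero degree. By Poincar\'e duality and the projection formula, $f$ is surjective on homology with coefficients in $\Q\Gamma$.

Now $H_n(Y_\rho;\Q\Gamma)$ is a sum of copies of $H_n(K\cap G_\rho;\Q)$, which is zero by Theorem \ref{t:top}(b). On the other hand, $H_n(X;\Q\Gamma)=H_n(\wh X;\Q)$ is nonzero by Theorem \ref{t:top}(c). This is a contradiction.
\end{proof}

\subsection{Homotopical height}
When $Q$ is degenerate, the obstruction already appears in degree $n$. The reason is that a class in $\ker Q$ can be moved to infinity in $N$, where $N$ is contractible on every fixed scale.

\begin{theorem}\label{t:height}
If $\ker Q\ne0$, then $\pi_i(U)\otimes\Q\ne0$ for some $2\le i\le n$.
\end{theorem}

\begin{proof}
Suppose not. All chains and homology groups below have rational coefficients. By the rational Hurewicz theorem and the finiteness of $\ker\rho$, we have $H_i(U_\rho)=0$ for $1\le i\le n$. The simplicial chains of $\til Y$ form a free $\Q G_\rho$--complex. So in degrees at most $n+1$ there is a $G_\rho$--equivariant, augmentation-preserving chain map
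\[s:C_*(\til Y)\longrightarrow C_*^{\rm sing}(U_\rho).\]

\smallskip\noindent\emph{Step 1: two maps to $N$.}
The zero divisor of the coordinate $x_i$, pulled back to $\til X_i$, is divisible by $m_i$. Since $\til X_i$ is simply connected, $x_i$ has a holomorphic $m_i$--th root $y_i$ there. Define
\[p=(y_i\circ p_i)_{i\in I}:\til X\longrightarrow N,\qquad f=(y_i\circ g_i)_{i\in I}:U_\rho\longrightarrow N .\]
The second map takes values in $N$ because the $g_i$ have a common projection to $\B$.

Elements of $K$ multiply each $y_i$ by roots of unity. So the subgroup $K'\subset K\cap G_\rho$ fixing all the $y_i$ has finite index in $K$. Put $X'=\til X/K'$ and $Y'=\til Y/K'$. Then $p$ descends to a proper finite holomorphic map $X'\to N$. Also, $f_\#s$ descends to a chain map $C_*(Y')\to C_*^{\rm sing}(N)$ in degrees at most $n+1$. Since $H_n(Y')=0$ by Theorem \ref{t:top}(b),
\begin{equation}\label{e:zero}
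f_\#s(\beta)\text{ is a boundary for every simplicial $n$--cycle $\beta$ in }X'.
\end{equation}

\smallskip\noindent\emph{Step 2: the two maps agree far from $\Delta$.}
There are finitely many $G_\rho$--orbits of simplices $\lambda$ in $\til X$. So there is $C_2$ such that, for all $i$ and all $\lambda$ of dimension at most $n$, the set $p_i(\lambda)\cup g_i(\operatorname{supp}s(\lambda))$ has diameter less than $C_2$ in $\til X_i$.

For each simplex $\lambda$ of $X'$ of dimension at most $n$, choose a ball $\Omega_\lambda\subset\B$ that is admissible \emph{for the standard arrangement}. We require that it contain the $C_2$--neighbourhood of the image of $\lambda$, and that it contain $\Omega_\mu$ for every face $\mu$ of $\lambda$. By Lemma \ref{l:adm} and induction on dimension, we can do this with all radii bounded by some $r_1$.

Call $\lambda$ \emph{far} if its image in $\B$ is at distance greater than $2r_1$ from $\Delta$. The far simplices form a subcomplex. If $\lambda$ is far, then $\Omega_\lambda$ does not contain $\Delta$. By Lemma \ref{l:local}(a), the preimage of $\Omega_\lambda$ in $N$ then has contractible components. These correspond to the choices of a branch of $x_i^{1/m_i}$ on $\Omega_\lambda$, for those $i$ with $H_i\cap\Omega_\lambda=\emptyset$.

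Let $W_\lambda$ be the component containing $p(\lambda)$. It also contains the support of $f_\#s(\lambda)$. To see this, lift $\lambda$ to $\til X$. Each point of $g_i(\operatorname{supp}s(\lambda))$ is joined to $p_i(\lambda)$ by a path in $\til X_i$ lying over $\Omega_\lambda$. If $H_i$ misses $\Omega_\lambda$, then $y_i$ is given by a single branch along such a path, as required.

Since $W_\mu\subset W_\lambda$ for faces $\mu$ of $\lambda$, the acyclic carrier theorem gives
\begin{equation}\label{e:same}
[f_\#s(\beta)]=p_*[\beta]\in H_n(N)\quad\text{for every $n$--cycle $\beta$ made of far simplices.}
\end{equation}

\smallskip\noindent\emph{Step 3: a far cycle.}
Choose $0\ne\alpha\in H_n(N)$ in the kernel of the intersection form. By Poincar\'e duality, $\alpha$ vanishes in Borel--Moore homology. So it is represented by cycles outside any given compact set. The map $p:X'\to N$ is proper of positive degree, and is therefore surjective on rational homology over any open subset of $N$. Hence $\alpha=p_*[\beta]$ for a cycle $\beta$ made of far simplices. Now \eqref{e:zero} and \eqref{e:same} give $\alpha=0$, a contradiction.
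\end{proof}

\section{Examples and Questions}\label{s:ex}

\subsection{Fermat cubics}
\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Take $m_0=\dots=m_n=3$. By \eqref{e:Q}, $\ker Q$ is a free abelian group of rank
\[\tfrac13\big(2^{n+1}+2(-1)^{n+1}\big)>0 .\]
Theorem \ref{A} follows from Theorems \ref{t:top} and \ref{t:coh}. The first assertion of Theorem \ref{B} is Theorem \ref{t:height}, and it bounds all four heights above by $n$. The variety $X\in\mathcal S$ bounds them below by $n$.
\end{proof}

\begin{eg}
For $n=2$, the local model is the Milnor fibre of the simple elliptic singularity $y_0^3+y_1^3+y_2^3=0$, and $H^2(G,\Z G)\cong(\Z G)^{2e}$. In particular $G$ is not simply connected at infinity. By \cite{BM}, the Gromov boundary of $G$ has first \v Cech cohomology of infinite rank. Here $ht_{\mathcal S}(G)=2$ and $\pi_2(X)$ is a free $\Z G$--module. So neither of the hypotheses in the positive results of \cite[Section 6.2]{BMP} on Question \ref{q:toledo} can be removed.
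\end{eg}

\subsection{Poincar\'e duality groups}
\begin{proof}[Proof of Theorem \ref{C}]
Take the $m_i$ to be distinct primes. The products $\zeta_0\cdots\zeta_n$ then run once through the primitive roots of unity of order $m_0\cdots m_n$. This order is not a prime power, so its cyclotomic polynomial takes the value $1$ at $1$. By \eqref{e:Q}, $Q$ is unimodular. By Theorem \ref{t:coh}, $H^k(G,\Z G)$ is $\Z$ for $k=2n$ and is zero otherwise. Since $G$ has a finite classifying space, it is a Poincar\'e duality group \cite[VIII.10]{Br}. Theorems \ref{t:top}(e) and \ref{t:asph} complete the proof.
\end{proof}

For $n=2$ and exponents $(2,3,5)$, the local model is the Milnor fibre of the $E_8$ singularity.

\subsection{Further Questions}
Our groups have cohomological dimension at least four, and we do not know whether they are linear. So the following cases are not decided here.

\begin{qn}
Is every K\"ahler group of cohomological dimension two a surface group?
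\end{qn}

\begin{qn}
Do Questions \ref{q:toledo} and \ref{q:kollar} have positive answers, up to finite index, for linear groups?
\end{qn}

\end{document}
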